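\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{cond}[thm]{Monodromy Condition}
\newtheorem{notation}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mfg}{\mathfrak{g}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Isospectral Deformations of Metrics on Closed Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
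\maketitle

\section{Introduction}\label{intro}

The spectrum of a closed Riemannian manifold is the list of eigenvalues of its Laplacian on functions, repeated according to multiplicity. Manifolds with the same list are called isospectral. They are strongly isospectral if their eigenvalues agree for every natural self-adjoint elliptic operator on a tensor bundle, and so in particular for the Hodge Laplacian on forms of every degree. An isospectral deformation is a continuous family of mutually isospectral metrics on one manifold, and it is trivial if all of its members are isometric. Two basic questions arise. How small can the dimension of a manifold with a nontrivial isospectral deformation be? Once the dimension is fixed, is the number of parameters bounded?

To our knowledge, all nontrivial deformations in the literature have dimension at least five. We show that they exist in dimension four, and we answer the second question in the negative.

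\begin{thm}\label{main}
For each $r\geq 2$ there is a closed four-manifold, a $T^2$-bundle over the surface of genus $r$, which carries a family of strongly isospectral, pairwise nonisometric, real-analytic metrics depending polynomially on a parameter in an open ball of $\R^{2r-2}$. In every dimension $n\geq 4$ there are strongly isospectral, pairwise nonisometric families with arbitrarily many parameters.
\end{thm}

The same construction gives isospectral deformations of locally homogeneous K\"ahler metrics in complex dimension three (Example~\ref{kuga}). We know of no earlier nontrivial isospectral deformation of K\"ahler metrics on a closed manifold.

The first isospectral deformations were found in 1984 by Gordon and Wilson \cite{GW84} on solvmanifolds. They moved a lattice in a connected Lie group by almost inner automorphisms, that is, automorphisms sending each element to a conjugate of itself. DeTurck and Gordon \cite{DG} placed these examples in a general framework based on the trace formula, and further deformations with fixed local geometry were given by Schueth \cite{Sch95} and Gornet \cite{Gt}. In the opposite direction, negatively curved metrics admit no nontrivial isospectral deformation (\cite{GK}, \cite{CS}), and isospectral sets of metrics on a surface are compact \cite{OPS}.

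A second source of examples is Gordon's torus action method \cite{Go}. One expands functions in Fourier series along the orbits of a torus and compares two metrics one mode at a time, using a different symmetry for each mode. Gordon and Wilson \cite{GW97} supplied this method with continuous families of linear maps $j$ into $\mathfrak{so}(m)$ whose values $j(z)$ are conjugate for each $z$ separately but not simultaneously. Their families led to deformations on $S^4\times T^2$ \cite{GGSWW} and, in work of Schueth, on $S^4\times S^3\times S^3$ \cite{Sch99}, on compact Lie groups \cite{Sch01}, and on $S^7$ \cite{Sch01b}. Schueth also reached dimension four, with isospectral pairs on $S^2\times T^2$ \cite{Sch01}. The linear maps available there do not come in nontrivial continuous families; see \cite[Remark 2.4(iii)]{Sch99}.

Our model is Proctor's construction of multiparameter deformations on the classical compact simple Lie groups \cite{Pr}. There, pointwise conjugacy gives isospectrality through the Fourier decomposition, a dimension count produces large families of inequivalent data, and a general nonisometry principle shows that only finitely many members of a family can give the same metric. We take the same three steps.

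The new ingredient is a torus which acts only locally and has a free group of hyperbolic matrices as its monodromy. This group permutes the nonzero Fourier modes without stabilizers. If the fibers are reglued by translations, the resulting phases can therefore be removed mode by mode, although no single translation removes them all. The number of parameters is governed by the rank of the free group, which can be arbitrarily large inside $SL_2(\Z)$.

In the language of \cite{GW84} and \cite{DG}, we are using almost inner automorphisms of a Lie group with infinitely many components. We prove that four is exactly the lowest dimension in which an almost inner deformation, in any group of isometries, can be nontrivial (Theorem~\ref{sharp}). We do not decide whether isospectral deformations of some other kind exist in dimension two or three.

Section~\ref{construction} defines the metrics and proves the isospectrality criterion. Section~\ref{examples} gives the examples for Theorem~\ref{main}, and Section~\ref{nonisometry} shows that they are nontrivial. The K\"ahler examples are in Section~\ref{kahler}. Section~\ref{low} treats dimensions below four.

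\section{Metric Construction}\label{construction}

\begin{notation}\label{setup}
Let $(B,g_B)$ be a closed connected Riemannian manifold, with universal cover $\tilde B$ and deck group $\Pi$. Let $V$ be a Euclidean vector space, $\Lambda\subset V$ a lattice of full rank, and $\rho:\Pi\to GL(\Lambda)\subset GL(V)$ a homomorphism. We write $\gamma v$ for $\rho(\gamma)v$. The group $G=V\rtimes\Pi$ acts on $X=\tilde B\times V$ by
\[
(w,\gamma)\cdot(b,v)=(\gamma b,\ \gamma v+w).
\]
Put $\Gamma=\Lambda\rtimes\Pi$ and $M=\Gamma\backslash X$. Then $M$ is a closed manifold, fibered over $B$ with fiber the torus $V/\Lambda$.

Choose a smooth, compactly supported function $\chi\geq0$ on $\tilde B$ with $\sum_{\delta\in\Pi}\chi(\delta^{-1}b)=1$ for all $b$. The inner products
\[
h_b(v,v)=\sum_{\delta\in\Pi}\chi(\delta^{-1}b)\,|\delta^{-1}v|^2
\]
on $V$ satisfy $h_{\gamma b}(\gamma v,\gamma v)=h_b(v,v)$. Hence
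\[
g_0=g_B+h_b(dv,dv)
\]
is a $G$-invariant metric on $X$. It descends to $M$ and is therefore complete.
\end{notation}

\begin{defn}\label{almostinner}
Let a group act linearly on a real vector space. A \emph{cocycle} is a map $c$ from the group to the vector space with $c(\gamma\delta)=c(\gamma)+\gamma c(\delta)$. We call $c$ \emph{almost inner} if for each $\gamma$ there is a vector $w_\gamma$ with $c(\gamma)=w_\gamma-\gamma w_\gamma$. It is a \emph{coboundary} if $w_\gamma$ can be chosen independently of $\gamma$.
\end{defn}

As usual, $H^1(\Pi,V)$ is the space of cocycles $c:\Pi\to V$ modulo coboundaries, and $[c]$ is the class of $c$. Each cocycle defines an automorphism of $G$,
\[
\Phi_c(w,\gamma)=(w+c(\gamma),\gamma).
\]
Conjugation by $(u,1)$ sends $(w,\gamma)$ to $(w+u-\gamma u,\gamma)$. So if $c$ is almost inner, then $\Phi_c$ preserves every conjugacy class of $G$.

\begin{notation}\label{metrics}
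For a cocycle $c$, put $\phi_c(b)=\sum_{\delta}\chi(\delta^{-1}b)\,c(\delta)$. The cocycle identity gives $\phi_c(\gamma b)=\gamma\phi_c(b)+c(\gamma)$. Thus the diffeomorphism $\Psi_c(b,v)=(b,v+\phi_c(b))$ of $X$ satisfies
\begin{equation}\label{equivariance}
\Psi_c\circ x=\Phi_c(x)\circ\Psi_c\qquad(x\in G).
\end{equation}
It follows that the metric
\[
g_c=\Psi_c^*g_0=g_B+h_b(dv+d\phi_c,\,dv+d\phi_c)
\]
descends to $M$, and that $(M,g_c)$ is isometric to $(\Phi_c(\Gamma)\backslash X,g_0)$. Note that $g_c$ is a polynomial of degree at most two in $c$.
\end{notation}

\begin{thm}\label{isospectral}
If $c$ is almost inner, then $(M,g_c)$ and $(M,g_0)$ are strongly isospectral. More precisely, let $E$ be a $G$-equivariant complex vector bundle over $X$. There is a linear isomorphism from the smooth $\Gamma$-invariant sections of $E$ onto the smooth $\Phi_c(\Gamma)$-invariant sections which commutes with every $G$-invariant differential operator on $E$.
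\end{thm}

\begin{proof}
Let $E_0$ be the restriction of $E$ to $\tilde B\times\{0\}$; the group $\Pi$ acts on it. Using the action of $V$, we regard a section of $E$ as a function $f(b,v)\in(E_0)_b$. It is invariant under $(w,\gamma)$ exactly when $f(\gamma b,\gamma v+w)=\gamma f(b,v)$.

Write $e(t)=e^{2\pi it}$, and let $\Lambda^*\subset V^*$ be the dual lattice. The group $\Pi$ acts on $\Lambda^*$ from the right by $\mu\gamma=\mu\circ\rho(\gamma)$. A smooth $\Lambda$-invariant section has a Fourier series
\[
f(b,v)=\sum_{\mu\in\Lambda^*}f_\mu(b)\,e(\mu(v)).
\]
Comparing coefficients, we find that $f$ is $\Phi_c(\Gamma)$-invariant if and only if
\begin{equation}\label{modes}
e\bigl(\mu(c(\gamma))\bigr)\,f_\mu(\gamma b)=\gamma f_{\mu\gamma}(b)
\qquad\text{for all }\mu,\gamma,b.
\end{equation}

Choose a representative $\mu_0$ in each $\Pi$-orbit in $\Lambda^*$, and define $\theta:\Lambda^*\to\R$ by
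\[
\theta(\mu_0\gamma)=\mu_0(c(\gamma)).
\]
To see that $\theta$ is well defined, suppose $\mu_0\gamma'=\mu_0\gamma$. Then $\gamma'=\delta\gamma$ with $\mu_0\delta=\mu_0$, and
\[
\mu_0(c(\gamma'))=\mu_0(w_\delta-\delta w_\delta)+(\mu_0\delta)(c(\gamma))=\mu_0(c(\gamma)).
\]
The cocycle identity now gives, for all $\mu$ and $\gamma$,
\begin{equation}\label{phase}
\theta(\mu\gamma)=\theta(\mu)+\mu(c(\gamma)).
\end{equation}

Define $U$ by $(Uf)_\mu=e(\theta(\mu))f_\mu$. Smoothness of $f$ means that each derivative of $f_\mu$ decays faster than any power of $|\mu|$, locally uniformly on $\tilde B$. Constant factors of modulus one do not affect this, so $U$ is a bijection of the smooth $\Lambda$-invariant sections. By \eqref{phase}, $f$ satisfies \eqref{modes} for the zero cocycle if and only if $Uf$ satisfies it for $c$. A $G$-invariant differential operator commutes with $V$, so it acts on each Fourier mode separately and commutes with $U$.

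Natural operators lift to $G$-invariant operators on $X$. Thus $U$ identifies their eigenspaces on the two quotients.
\end{proof}

\begin{remark}
Several of these ingredients are classical. Regluing a torus fibration by translations is the Shafarevich--Tate twist of complex geometry; see, for example, \cite{AR}. Sah \cite{Sah} used cocycles which are trivial on cyclic subgroups to construct class-preserving automorphisms of finite groups. For torus bundles over the circle, the grouping of Fourier modes into monodromy orbits appears in \cite{BDV}.
\end{remark}

\section{Examples of Isospectral Deformations on Four-Manifolds}\label{examples}

We look for monodromy representations with many almost inner cocycles.

\begin{cond}\label{monodromy}
The homomorphism $\rho$ is nontrivial, and no element of $\rho(\Pi)$ other than the identity has a root of unity as an eigenvalue.
\end{cond}

Under this condition, $1-\rho(\gamma)$ is invertible for all $\gamma\notin\ker\rho$. So a cocycle is almost inner if and only if it vanishes on $\ker\rho$, that is, if and only if it is pulled back from a cocycle of the group $\rho(\Pi)$. Also $\Pi$ fixes no nonzero vector, so the coboundaries form a space of dimension $\dim V$.

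\begin{thm}\label{families}
Let $B$ be a closed orientable surface of genus $r\geq2$, and let $V=\R^2$ and $\Lambda=\Z^2$. There is a homomorphism $\rho:\Pi\to SL_2(\Z)$ satisfying Condition~\ref{monodromy} for which the almost inner cocycles modulo coboundaries form a space of dimension $2r-2$.
\end{thm}

\begin{proof}
For $1\leq i\leq r$, put $n_i=3i-1$ and
\[
A_i=\begin{bmatrix}n_i&n_i^2-1\\ 1&n_i\end{bmatrix}\in SL_2(\Z).
\]
On $\R\cup\{\infty\}$ this matrix acts by $x\mapsto n_i-1/(x+n_i)$. The $2r$ closed intervals $I(A_i^{\pm1})=[\pm n_i-1,\pm n_i+1]$ are pairwise disjoint, and each letter $s=A_i^{\pm1}$ maps the complement of $I(s^{-1})$ into the interior of $I(s)$.

A nonempty cyclically reduced word $s_1\cdots s_m$ therefore maps $I(s_1)$ into its own interior, and its inverse does the same to the disjoint interval $I(s_m^{-1})$. So the word acts nontrivially and has two distinct real fixed points. Its eigenvalues are consequently real and different from $\pm1$. Every nonempty reduced word is conjugate to a cyclically reduced one. Hence the $A_i$ freely generate a group in which no element other than the identity has a root of unity as an eigenvalue.

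Write $\Pi=\langle a_1,b_1,\dots,a_r,b_r\mid\prod[a_i,b_i]\rangle$, and set $\rho(a_i)=A_i$ and $\rho(b_i)=1$. A cocycle of the free group $\rho(\Pi)$ may be prescribed arbitrarily on the $r$ generators. Thus the almost inner cocycles have dimension $2r$, while the coboundaries have dimension $2$.
\end{proof}

\begin{example}\label{four} Deformations in dimension four.

Give the surface $B$ of genus $r$ a hyperbolic metric, and take $\rho$ from Theorem~\ref{families}. Then $M$ is a closed four-manifold. Let $W$ be a linear complement to the coboundaries in the space of almost inner cocycles. By Theorem~\ref{isospectral}, the metrics $g_c$ with $c\in W\cong\R^{2r-2}$ are strongly isospectral.
\end{example}

\begin{remark}\label{analytic}
These metrics can be made real analytic. Realize $\tilde B$ as the hyperboloid in Minkowski space, so that $\cosh d(o,b)=-\langle o,b\rangle$ for a base point $o$. In place of a compactly supported function, take
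\[
\chi(b)=e^{\langle o,b\rangle}\Big/\sum_{\delta\in\Pi}e^{\langle\delta o,b\rangle}.
\]
Word length in $\Pi$ is comparable to $d(o,\delta o)$. So $\|\rho(\delta)^{-1}\|$ and $|c(\delta)|$ grow at most exponentially with this distance, as does the number of orbit points. On the other hand, $|e^{\langle\delta o,b\rangle}|$ decays doubly exponentially, locally uniformly for $b\in\C^3$ with real part in the open forward cone. Hence $h_b$ and $\phi_c$ are real analytic. The compact support of $\chi$ was needed only for the convergence of these two series.
\end{remark}

\begin{example}\label{higher} Deformations in each dimension $n>4$.

Take the products of the metrics in Example~\ref{four} with a round sphere $S^{n-4}$. These are the metrics of Section~\ref{construction} for the base $B\times S^{n-4}$, with $\rho$, $h$, $c$ and $\phi_c$ pulled back from $B$. So they too are strongly isospectral.
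\end{example}

\section{Nonisometry of Examples}\label{nonisometry}

Throughout this section, $B$ is a closed orientable hyperbolic surface and $\rho$ satisfies Condition~\ref{monodromy}. The dimension of $V$ is arbitrary. Put $S=\Pi\setminus\ker\rho$. This set generates $\Pi$, being the complement of a proper subgroup, and it is closed under taking nonzero powers. Each $\gamma\neq1$ in $\Pi$ translates a geodesic $\Ax(\gamma)\subset\tilde B$, whose endpoints we denote by $\gamma^\pm$. For an isometry $x$ of $(X,g_0)$, let $\Min(x)$ be the set of points $p$ at which $d(p,xp)$ is smallest.

We will recover $[c]$ from the relative position of the sets $\Min(x)$. The idea of detecting an isospectral deformation through the position of closed geodesics goes back to work of DeTurck, Gluck, Gordon and Webb on nilmanifolds \cite{DGGW}.

\begin{lemma}\label{minset}
Let $\gamma\in S$ and $w\in V$, and let $p$ be the unique fixed point of $v\mapsto\gamma v+w$. Then $\Min(w,\gamma)=\Ax(\gamma)\times\{p\}$.
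\end{lemma}

\begin{proof}
Projection to $\tilde B$ preserves the length of a curve whose $V$-component is constant, and it strictly shortens every other curve. Since $X$ is complete, we get $d((b,v),(b',v'))\geq d(b,b')$, with equality exactly when $v=v'$. So the displacement of $(b,v)$ is at least the translation length of $\gamma$, with equality exactly when $b\in\Ax(\gamma)$ and $\gamma v+w=v$.
\end{proof}

\begin{lemma}\label{crossing}
For any $\gamma,\delta\in S$ there is an element of $S$ whose axis meets both $\Ax(\gamma)$ and $\Ax(\delta)$.
\end{lemma}

\begin{proof}
The geodesics crossing both axes transversally form a nonempty open set in the space of pairs of endpoints. Closed geodesics are dense in the unit tangent bundle of $B$, so this set contains the axis of some $\eta\in\Pi$. If $\eta\in S$, we are done. Otherwise $\eta^m\gamma\eta^m\in S$ for all $m$, and it suffices to show that its fixed points tend to $\eta^\pm$.

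The points $\eta^\pm$ lie on opposite sides of $\Ax(\gamma)$, and $\gamma$ preserves each side. Choose small closed arcs $J^\pm$ around $\eta^\pm$ within these sides, so that $\gamma J^+\cap J^-=\emptyset$. For large $m$, the map $\eta^{\pm m}$ sends the complement of $J^\mp$ into $J^\pm$. Then $\eta^m\gamma\eta^m$ maps $J^+$ into itself, and its inverse maps $J^-$ into itself. So it has a fixed point in each arc.
\end{proof}

Let $\alpha$ be an automorphism of $\Gamma$. Since $\Pi$ has no nontrivial abelian normal subgroup, $\Lambda$ is the largest abelian normal subgroup of $\Gamma$, and $\alpha$ preserves it. We may therefore write
\[
\alpha(\lambda,1)=(A\lambda,1),\qquad\alpha(0,\gamma)=(z(\gamma),\beta(\gamma)),
\]
where $A\in GL(\Lambda)$, $\beta\in\mathrm{Aut}(\Pi)$, and $A\rho(\gamma)A^{-1}=\rho(\beta(\gamma))$. The map $z\circ\beta^{-1}$ is a cocycle, and $c\mapsto A\circ c\circ\beta^{-1}$ preserves both cocycles and coboundaries. Thus $\alpha$ defines an affine map of $H^1(\Pi,V)$,
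\[
\alpha_*[c]=[(A\circ c-z)\circ\beta^{-1}].
\]

\begin{prop}\label{rigidity}
Let $f:(M,g_c)\to(M,g_{c'})$ be an isometry. Let $\tilde f$ be a lift to $X$, and define $\alpha\in\mathrm{Aut}(\Gamma)$ by $\alpha(x)=\tilde fx\tilde f^{-1}$. Then $[c']=\alpha_*[c]$.
\end{prop}

\begin{proof}
The map $F=\Psi_{c'}\tilde f\Psi_c^{-1}$ is an isometry of $(X,g_0)$. By \eqref{equivariance} it conjugates $\Phi_c(x)$ to $\Phi_{c'}(\alpha(x))$, so
\begin{equation}\label{mins}
F\bigl(\Min\Phi_c(x)\bigr)=\Min\Phi_{c'}(\alpha(x))\qquad(x\in\Gamma).
\end{equation}
Let $F_V$ denote the $V$-component of $F$.

Fix $\gamma\in S$. Let $p_\gamma$ and $p'_\gamma$ be the fixed points of $\Phi_c(0,\gamma)$ and $\Phi_{c'}(\alpha(0,\gamma))$, acting affinely on $V$. Let $q\in\Q\Lambda$, say $q\in\frac1N\Lambda$. Since $\gamma$ permutes the finite set $\frac1N\Lambda/\Lambda$, there is an $m\geq1$ with $\lambda=q-\gamma^mq\in\Lambda$. Put $x=(\lambda,1)(0,\gamma)^m$. Then $\Phi_c(x)$ and $\Phi_{c'}(\alpha(x))$ act on $V$ by
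\[
v\mapsto p_\gamma+\gamma^m(v-p_\gamma)+\lambda
\quad\text{and}\quad
v\mapsto p'_\gamma+\beta(\gamma)^m(v-p'_\gamma)+A\lambda .
\]
Their fixed points are $p_\gamma+q$ and $p'_\gamma+Aq$. Both $\gamma^m$ and $\beta(\gamma)^m$ lie in $S$, and $\Ax(\gamma^m)=\Ax(\gamma)$. So Lemma~\ref{minset} and \eqref{mins} give $F_V(b,p_\gamma+q)=p'_\gamma+Aq$ for all $b\in\Ax(\gamma)$. As $\Q\Lambda$ is dense in $V$, we conclude that
\[
F_V(b,v)=Av+u_\gamma\qquad(b\in\Ax(\gamma),\ v\in V),
\]
where $u_\gamma=p'_\gamma-Ap_\gamma$.

In particular, $u_\gamma=u_\delta$ whenever the axes of $\gamma,\delta\in S$ meet. By Lemma~\ref{crossing}, all the $u_\gamma$ are equal to a single vector $u$. For $\gamma\in S$, the map $v\mapsto Av+u$ conjugates the action of $\Phi_c(0,\gamma)$ on $V$ to that of $\Phi_{c'}(\alpha(0,\gamma))$, because it matches their linear parts and their fixed points. Since $S$ generates $\Pi$, the same holds for every $\gamma\in\Pi$. Comparing translation parts gives
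\[
c'(\beta(\gamma))=Ac(\gamma)-z(\gamma)+u-\beta(\gamma)u,
\]
which is the assertion.
\end{proof}

\begin{thm}\label{generic}
Let $W$ be a vector space of cocycles containing no nonzero coboundary. In any compact subset of $W$, only finitely many $c$ give metrics $g_c$ in any one isometry class. Moreover, there is a dense open set $\mathcal O\subset W$ such that each $c_0\in\mathcal O$ has a neighborhood on which the metrics $g_c$ are pairwise nonisometric.
\end{thm}

\begin{proof}
Regard $W$ as a subspace of $H^1(\Pi,V)$, and let $K\subset W$ be a closed ball. The metrics $g_c$ with $c\in K$ are uniformly equivalent to $g_0$. So the isometries between them are self-maps of $(M,g_0)$ with a common Lipschitz constant. Uniformly close maps are homotopic, and hence, by the Arzel\`a--Ascoli theorem, these isometries lie in finitely many homotopy classes. With suitable lifts, they induce only finitely many automorphisms of $\Gamma$.

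By Proposition~\ref{rigidity}, there are therefore affine maps $L_1,\dots,L_N:W\to H^1(\Pi,V)$ with the following property: if $c,c'\in K$ and $g_c$ is isometric to $g_{c'}$, then $c'=L_i(c)$ for some $i$. This proves the first statement.

For each $L_i$ other than the inclusion, the set $\{c\in W: L_i(c)=c\}$ is empty or a proper affine subspace. Let $c_0$ be an interior point of $K$ lying in none of these sets. A small enough ball around $c_0$ is disjoint from its image under each such $L_i$, so the metrics parameterized by it are pairwise nonisometric. The set of points having such a ball is open, and it is dense because $K$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{generic} to the space $W$ of Example~\ref{four}, with the analytic metrics of Remark~\ref{analytic}. This proves the statement in dimension four.

For $n>4$ we use Example~\ref{higher}. By a theorem of Eschenburg and Heintze \cite{EH}, a closed connected Riemannian manifold is a Riemannian product of indecomposable factors which are unique up to order. Thus a common factor $S^{n-4}$ can be cancelled, and the product metrics remain pairwise nonisometric.
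\end{proof}

\section{Examples of Isospectral Deformations of K\"ahler Metrics}\label{kahler}

The arguments of Sections~\ref{construction} and~\ref{nonisometry} used only the smoothness and equivariance of the inner products $h_b$. We now apply them to Kuga's families of abelian surfaces \cite{Ku}, where there is a canonical choice of $h_b$.

\begin{example}\label{kuga}
Let $D$ be a quaternion division algebra over $\Q$ with $D\otimes\R\cong M_2(\R)$. Put $V=M_2(\R)$, and let $\Lambda$ be an order in $D$. The elements of norm one in $\Lambda$ form a cocompact lattice in $SL_2(\R)$ \cite[Chapter 5]{Ka}. Let $\Pi$ be a torsion-free subgroup of finite index, and let $B$ be the quotient of the upper half-plane by $\Pi$. Its genus $r$ can be made arbitrarily large by shrinking $\Pi$.

Let $\rho$ be left multiplication. For $\gamma\neq1$ and $m\geq1$, the element $1-\gamma^m$ of $D$ is nonzero and hence invertible. So $\rho$ is injective, Condition~\ref{monodromy} holds, and every cocycle is almost inner. A cocycle is given by $2r$ vectors of $V$ subject to one $V$-valued linear equation. Thus
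\[
\dim H^1(\Pi,V)\geq 8r-4-4=8r-8.
\]

Write $\tau=x+iy$ for the coordinate on the upper half-plane, and $(u_k,v_k)^t$, $k=1,2$, for the columns of an element of $V$. Set
\[
g_0=\frac{|d\tau|^2}{y^2}+\sum_{k=1}^2\frac{|du_k-\tau\,dv_k|^2}{y},
\]
and give $X$ the complex coordinates $\tau$ and $\zeta_k=u_k-\tau v_k$. A matrix in $SL_2(\R)$ with bottom row $(s,t)$ divides $\zeta_k$ and $du_k-\tau\,dv_k$ by $s\tau+t$, and it divides $y$ by $|s\tau+t|^2$. A translation of $V$ adds an affine function of $\tau$ to $\zeta_k$. So $V\rtimes SL_2(\R)$ acts transitively on $X$ by holomorphic isometries.

The forms $du_k-\tau\,dv_k=d\zeta_k+v_k\,d\tau$ have type $(1,0)$, so $g_0$ is Hermitian. Its fundamental form is
\[
\frac{dx\wedge dy}{y^2}-\sum_{k=1}^2du_k\wedge dv_k,
\]
which is closed. Each $\Phi_c(\Gamma)\backslash X$ is therefore a closed, locally homogeneous K\"ahler manifold of complex dimension three. By Theorem~\ref{isospectral}, these manifolds are strongly isospectral, and they are also isospectral on $(p,q)$-forms for all $p$ and $q$. By Theorem~\ref{generic}, they include a pairwise nonisometric family with $8r-8$ parameters.
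\end{example}

\section{Almost Inner Deformations in Dimensions Below Four}\label{low}

\begin{defn}
A smooth path of metrics $g_t$ on a closed connected manifold $M$ is an \emph{almost inner deformation} if there are a Riemannian manifold $X$ and a smooth path of isometries $\Psi_t:(\tilde M,g_t)\to X$ with the following property. For each deck transformation $\gamma$, the isometries $\Psi_t\gamma\Psi_t^{-1}$ all lie in one conjugacy class of $\Isom(X)$.
\end{defn}

This includes the deformations of Gordon and Wilson \cite{GW84}. By \eqref{equivariance}, it also includes every smooth path in the families constructed above.

\begin{lemma}\label{vanishing}
Let $X$ be a complete, simply connected Riemannian manifold of dimension at most three. Let $\Gamma$ be a discrete cocompact subgroup of $I=\Isom(X)$, with $\Gamma\backslash X$ compact, and let $\mfg$ be the Lie algebra of $I$. Then every almost inner cocycle $c:\Gamma\to\mfg$ for the adjoint action is a coboundary.
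\end{lemma}

\begin{proof}
Restriction to a subgroup of finite index is injective on $H^1$ with coefficients in a real vector space, so we may pass to such subgroups freely. The cocycle vanishes on the kernel of $\Ad$, and it is a coboundary on each cyclic subgroup. The lemma thus holds whenever $\Ad(\Gamma)$ is virtually cyclic, which includes the case that it is finite.

The group $I$ contains a lattice and so is unimodular. Its identity component $I^0$ contains the cocompact lattice $\Gamma\cap I^0$, and it acts effectively on each principal orbit. If these orbits have dimension at most one, then $\dim\mfg\leq1$ and $\Ad(\Gamma)\subset\{\pm1\}$, and we are done.

Otherwise $I/I^0$ acts properly and isometrically on $X/I^0$, which is a point or a connected one-manifold, possibly with boundary. Hence $I/I^0$ is virtually cyclic. If the principal orbits are surfaces, they have constant curvature, and unimodularity leaves
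\[
\mfg=\R^2,\quad\mathfrak{so}(3),\quad\mathfrak{sl}_2(\R),\quad\text{or}\quad\mathfrak e(2).
\]
Here $\mathfrak e(m)=\R^m\rtimes\mathfrak{so}(m)$. Suppose instead that $X$ is a homogeneous three-manifold. By the classification of those with compact quotients (\cite{Sc}, \cite{Mi}; see also \cite[\S1.1]{LSS}), either $X$ is compact, or $X=S^2\times\R$, or $\mfg$ is one of
\[
\mathfrak{sl}_2(\R),\quad\mathfrak{sl}_2(\R)\oplus\R,\quad\mathfrak{sl}_2(\C),\quad
\mathfrak e(2),\quad\mathfrak e(3),\quad\mathfrak{nil}\rtimes\mathfrak{so}(2),\quad\mathfrak{sol}.
\]
When $X$ is homogeneous, $I/I^0$ is finite, and we assume $\Gamma\subset I^0$.

\emph{Case 1: $\mfg=\R^2$, or $I^0$ is compact, or $X=S^2\times\R$.} In the first situation $\Ad$ factors through $I/I^0$. In the other two, $\Gamma$ itself is virtually cyclic. So $\Ad(\Gamma)$ is virtually cyclic.

\emph{Case 2: $\mfg=\mathfrak s$ or $\mathfrak s\oplus\R$, where $\mathfrak s=\mathfrak{sl}_2(\mathbb K)$ and $\mathbb K=\R$ or $\C$.} The summand $\R$, if present, is a trivial module, so $c$ takes values in $\mathfrak s$. By the Borel density theorem and Burnside's theorem, $\Ad$ maps the group algebra $\mathbb K[\Gamma]$ onto $\End_{\mathbb K}(\mathfrak s)$. Extend $\partial(\gamma)=\ad(c(\gamma))\Ad(\gamma)$ linearly to $\mathbb K[\Gamma]$. Then
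\[
\partial(xy)=\partial(x)\Ad(y)+\Ad(x)\partial(y).
\]
Moreover $\tr\partial=0$, because $\partial(\gamma)=[\ad w_\gamma,\Ad\gamma]$. If $\Ad(x)=0$, then $\tr(\partial(x)\Ad(y))=0$ for all $y$, and so $\partial(x)=0$. Thus $\partial$ descends to a derivation of the matrix algebra $\End_{\mathbb K}(\mathfrak s)$, which must be inner. This gives an endomorphism $Y$ with $\ad c(\gamma)=Y-\Ad(\gamma)Y\Ad(\gamma)^{-1}$ for all $\gamma$. Projecting $Y$ to $\ad\mathfrak s$, orthogonally for the trace form, shows that $c$ is a coboundary.

\emph{Case 3: $\mfg=\mathfrak e(m)$.} After passing to finite index, each $\Ad(\gamma)$ is the adjoint action of a translation $\tau(\gamma)$, where $\tau:\Gamma\to\R^m$ is a homomorphism whose image spans $\R^m$. If $X$ is flat, this is Bieberbach's theorem. If $X$ is the universal cover of the motion group of the plane, it follows by viewing that group as a simply transitive group of motions of $\R^3$. If the orbits are planes in a three-manifold, the translations in $\Gamma\cap I^0$ form a lattice in $\R^2$. The group $\Gamma$ preserves this lattice and acts on $\R^2$ by similarities, hence through a finite group. An automorphism of $\mathfrak e(2)$ fixing $\R^2$ pointwise is the adjoint action of a translation, so the claim holds here too.

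Now $c(\gamma)\in\mathfrak{so}(m)\tau(\gamma)$. So $c$ is a homomorphism into $\R^m$ with $\langle c(\gamma),\tau(\gamma)\rangle=0$. Extend $c$ and $\tau$ linearly to $H_1(\Gamma,\R)$. Polarization gives
\[
\langle c(x),\tau(y)\rangle+\langle c(y),\tau(x)\rangle=0.
\]
Hence $c$ vanishes on $\ker\tau$, and $c=J\circ\tau$ for some $J\in\mathfrak{so}(m)$. This is a coboundary.

\emph{Case 4: $\mfg=\mathfrak{nil}\rtimes\mathfrak{so}(2)$.} We may assume that $\Gamma$ is a lattice in the Heisenberg group. Modulo its center, $\mfg$ is $\mathfrak e(2)$. By the argument of Case 3, after subtracting a coboundary, $c$ is a homomorphism into the center. It is then a linear function of the image of $\gamma$ in $H_1(\Gamma,\R)=\R^2$. Every such function has the form $\gamma\mapsto[w,\log\gamma]=w-\Ad(\gamma)w$ with $w\in\mathfrak{nil}$.

\emph{Case 5: $\mfg=\mathfrak{sol}=\R^2\rtimes\R H$, with $H=\mathrm{diag}(1,-1)$.} The group $L=\Gamma\cap\R^2$ is a lattice in $\R^2$, and $\Gamma/L$ is cyclic. For $\lambda\in L$ we have $c(\lambda)\in\R H\lambda$. So $H^{-1}c|_L$ extends to a linear map with every nonzero lattice vector as an eigenvector, and this map is a scalar. After subtracting the coboundary of a multiple of $H$, we have $c|_L=0$. Then $c$ is a cocycle of $\Gamma/L$ with values in $\R^2$. A generator acts on $\R^2$ without eigenvalue one, so $c$ is a coboundary.
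\end{proof}

\begin{thm}\label{sharp}
A closed $n$-manifold with a nontrivial almost inner deformation exists if and only if $n\geq4$.
\end{thm}

\begin{proof}
For $n\geq4$, take a line segment in one of the families of Theorem~\ref{main}.

Let $n\leq3$, and let $g_t$ be an almost inner deformation. Put $\sigma_t(\gamma)=\Psi_t\gamma\Psi_t^{-1}$. Fix $t$, and consider the vector field $Y=\dot\Psi_t\circ\Psi_t^{-1}$ on $X$. Differentiating $\Psi_t\gamma=\sigma_t(\gamma)\Psi_t$ shows that
\[
c(\gamma)=Y-\sigma_t(\gamma)_*Y=\dot\sigma_t(\gamma)\sigma_t(\gamma)^{-1}
\]
is a cocycle with values in the Killing fields of $X$. A smooth curve contained in an orbit of a Lie group is tangent to that orbit. Applied to conjugacy classes, this says that $c$ is almost inner.

By Lemma~\ref{vanishing}, there is a Killing field $w$ such that $Y-w$ is invariant under all $\sigma_t(\gamma)$. Its pullback by $\Psi_t$ descends to a vector field $Z$ on $M$ with $\dot g_t=\mathcal L_Zg_t$. Thus $g_{t+\epsilon}$ differs by $O(\epsilon^2)$ from the pullback of $g_t$ under the time-$\epsilon$ flow of $Z$. The Gromov--Hausdorff distance from $(M,g_0)$ to $(M,g_t)$ therefore has derivative zero at every $t$. It vanishes identically, so all the $g_t$ are isometric.
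\end{proof}

\end{document}
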